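\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{hypN}{Hypothesis (N-4)}
\newtheorem*{hypR}{Hypothesis (R-$H$)}
\newtheorem*{hypS}{Hypothesis (S)}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\hc}{\widehat c}
\newcommand{\ha}{\widehat a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\KL}{KL}

\title{A sharp regularity threshold for volatility functionals\\ of discretized processes plus noise}
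\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A continuous It\^o semimartingale with volatility $\sigma$ is observed with noise at $n$ times per unit interval, and $\int_0^tf(\sigma_s^2)\,ds$ is to be estimated for a smooth function $f$. We construct a pre-averaging estimator which satisfies a functional stable central limit theorem, with rate $n^{-1/4}$ and with the efficient variance, as soon as $\sigma^2$ is H\"older continuous in mean square with an exponent $H>2/5$. The volatility need not be a semimartingale, and it may depend on the driving Brownian motion in any adapted way. The value $2/5$ is sharp: for each $H<2/5$ there is a model in which no estimator of the quarticity has the rate $n^{-1/4}$. For $1/10\le H\le2/5$ we show that the minimax rate is $n^{-5H/(10H+4)}$.
\end{abstract}

\section{Introduction}

High-frequency records of a price carry information on its integrated variance, and also on nonlinear functionals of its volatility, the best known being the quarticity. At the frequencies now available these records are contaminated by microstructure noise, and with $n$ observations the best rate of estimation drops from $n^{-1/2}$ to $n^{-1/4}$ \cite{GJ}. The pre-averaging method \cite{PV,JLMPV} reaches this rate by replacing the returns with local weighted sums of returns.

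For nonlinear functionals the basic result is Theorem 4.1 of Jacod, Podolskij and Vetter \cite{JPV}. It gives a stable central limit theorem (CLT), at a fixed time $t$, for an estimator of $\int_0^t|\sigma_s|^p\,ds$. There $p$ is an even integer, the noise has $4p$ moments, and the volatility $\sigma$ is itself an It\^o semimartingale (see also \cite{PV2} and Chapter 16 of \cite{JP}). Chen \cite{Ch} proved a functional CLT for $\int_0^tf(\sigma_s^2)\,ds$ with $f$ of class $C^3$, by combining pre-averaging with the plug-in method developed for noise-free data in \cite{JR} (see also \cite{LLX}). His result allows for jumps and for several dimensions. It requires both the volatility and the noise variance to be It\^o semimartingales, and it leaves open the questions of efficiency and of long-memory volatility. Efficient estimators are available for linear $f$ \cite{Re,AB}. For nonlinear $f$, the asymptotic equivalence of Rei\ss\ \cite{Re} identifies the efficient variance when the noise is Gaussian and the volatility is deterministic, with a H\"older exponent above $(1+\sqrt5)/4\approx0.81$.

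On the other hand, there is empirical evidence that volatility may be rougher than a semimartingale \cite{GJR}. Limit theorems for rough volatility have been proved under Volterra-type specifications, for example for the roughness index \cite{CHLRS} and for the leverage effect \cite{CCWX}. The aim of this paper is to find how much regularity of the volatility is needed for the CLT when no such structure is assumed.

More precisely, we observe $Z_t=X_t+\chi_t$ at the times $i\Delta_n$, where $\Delta_n\to0$. The process $X$ is a continuous It\^o semimartingale with spot variance $c=\sigma^2$. Conditionally on $X$, the errors $\chi_t$ are independent and centered, with variances $\alpha_t^2$. The target is
\[
V(f)_t=\int_0^tf(c_s)\,ds,
\]
and regularity is measured by the condition $\E|c_t-c_s|^2\le K|t-s|^{2H}$. A semimartingale volatility corresponds to $H=1/2$. We prove the following.
\begin{itemize}
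\item[(i)] If $H>2/5$, a single estimator, which does not depend on $H$, satisfies a functional stable CLT with rate $\Delta_n^{1/4}$. Four moments of the noise are enough, and $\alpha$ need only be c\`adl\`ag. When $\sigma$ and $\alpha$ stay away from $0$, the conditional variance is the efficient one, $8\int_0^t\alpha_s|\sigma_s|^3f'(c_s)^2\,ds$, and all real powers of $|\sigma|$ are covered.
\item[(ii)] If $H<2/5$ and $f$ is nonlinear, the rate $\Delta_n^{1/4}$ is out of reach for every estimator. This already happens in one fixed model with i.i.d.\ Gaussian noise.
\item[(iii)] If $1/10\le H\le2/5$, the minimax rate is $\Delta_n^{5H/(10H+4)}$.
\end{itemize}

The estimator expands $f$ to the second order around a pilot estimate and evaluates the quadratic term by a $U$-statistic. This device comes from the estimation of density functionals \cite{BR,BM,La}, where the critical regularity is $1/4$. The additional difficulty here is that the volatility can react to past estimation errors. We limit the effect of this reaction by pre-averaging the earlier factor of the $U$-statistic over a window which is much \emph{shorter} than the usual one. The error of that factor then comes mostly from the noise, to which the volatility cannot react. The other ingredients are known: the noise correction is the autocovariance correction of Zhou \cite{Zh}, the exponential weight is due to Koike \cite{Ko}, and local tuning by a pilot is used in \cite{JM,AB}.

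For the lower bounds we construct a nonconstant volatility under which $X$, sampled on an intermediate grid, has exactly the law of a Brownian motion. The construction uses the Rosenblatt transformation \cite{Ro} and the martingale of Bass \cite{Ba}. A related idea, with jumps that react to the price, has recently been used by Liu \cite{Liu} for other functionals and without noise.

Only continuous one-dimensional processes are considered, so the results on jumps in \cite{JPV,Ch} are not extended. The minimax rate for $H<1/10$ is not determined.

Section \ref{sec2} contains the assumptions and the estimator. The CLT is stated in Section \ref{sec3} and the results on optimality in Section \ref{sec4}. All proofs are in Section \ref{sec5}.

\section{The setting}\label{sec2}

On a filtered space $(\Omega^{(0)},\F^{(0)},(\F^{(0)}_t),\PP^{(0)})$ satisfying the usual conditions we have a Brownian motion $W$ and the process
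\begin{equation}\label{X}
X_t=X_0+\int_0^tb_s\,ds+\int_0^t\sigma_s\,dW_s,\qquad c_t=\sigma_t^2 .
\end{equation}
We use the noise model of \cite{JPV}. For each $t$, a transition kernel $Q_t$ from $(\Omega^{(0)},\F^{(0)}_t)$ to $\R$ is given. The space is extended to $(\Omega,\F,\PP)$, which carries variables $\chi_t$ that are independent given $\F^{(0)}$, with conditional laws $Q_t$. Put
\[
\F_t=\bigcap_{s>t}\F^{(0)}_s\vee\sigma(\chi_r:r<s),\qquad
\G_t=\bigcap_{s>t}\F^{(0)}\vee\sigma(\chi_r:r<s).
\]
Then $W$ is an $(\F_t)$-Brownian motion. We observe $Z=X+\chi$ at the times $i\Delta_n$, and we write $\Delta_iY=Y_{i\Delta_n}-Y_{(i-1)\Delta_n}$ for any process $Y$.

\begin{hypN}
We have $\int z\,Q_t(dz)=0$, and the process $\int z^4\,Q_t(dz)$ is locally bounded. We set $\alpha_t=(\int z^2\,Q_t(dz))^{1/2}$.
\end{hypN}

\begin{hypR}
Here $0<H\le1$. The process $b$ is optional and locally bounded, $\sigma$ is optional, and $c$ is c\`adl\`ag. There are $(\F^{(0)}_t)$-stopping times $T_r\uparrow\infty$ and c\`adl\`ag $(\F^{(0)}_t)$-adapted processes $c^r$ such that $c^r=c$ on $[0,T_r)$ and
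\[
\E|c^r_t-c^r_s|^2\le K_r|t-s|^{2H},\qquad s,t\le r .
\]
\end{hypR}

\begin{example}
If $\sigma$ is an It\^o semimartingale with locally bounded coefficients, with or without jumps, then (R-$1/2$) holds. This includes Hypothesis (K) of \cite{JPV}. Hypothesis (R-$H$) holds when $c$ is a locally Lipschitz function of $\int_0^t(t-s)^{H-1/2}\gamma_s\,dB_s$, where $\gamma$ is bounded and predictable and $B$ is any Brownian motion, for instance $W$. The hypothesis is also preserved under sums and products of such variance processes.
\end{example}

A \emph{weight of length $k$} is a nonnegative sequence $g=(g_j)_{j\in\mathbb Z}$ which vanishes outside $\{3,\dots,k-1\}$ and satisfies $\Delta_n\sum_jg_j^2=1$. With $g'_j=g_j-g_{j-1}$, we set
\begin{equation}\label{phi}
\overline Y(g)_i=\sum_jg_j\,\Delta_{i+j}Y,\qquad
\phi(Y,g)_i=\overline Y(g)_i^2+\sum_jg_j'^2\,\Delta_{i+j-1}Y\,\Delta_{i+j}Y .
\end{equation}
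These variables depend only on $Y_{(i+1)\Delta_n},\dots,Y_{(i+k)\Delta_n}$.

We need four lengths, all of them multiples of $\Delta_n$: a short window $v_n=k'_n\Delta_n$, a long window $u_n=k_n\Delta_n$, a maximal lag $\ell_n$ and a block length $h_n$. The short weight $\widetilde g$ and, for $\lambda>0$, the long weight $g^\lambda$ are the normalized versions of
\[
\big(k'_n/2-2-|j-k'_n/2|\big)^+\qquad\text{and}\qquad
\big(e^{-\lambda\sqrt{\Delta_n}\,|j-k_n/2|}-e^{-\lambda\sqrt{\Delta_n}\,(k_n/2-2)}\big)^+ .
\]
With $t_m=mh_n$, the windows and the pairs of windows in the $m$th block are indexed by
\[
I_m=\{i:t_m\le i\Delta_n\le t_{m+1}-u_n\},\qquad
P_m=\{(j,i)\in I_m^2:u_n\le(i-j)\Delta_n\le\ell_n\}.
\]
The symbol $\Av$ denotes an arithmetic mean. For $m\ge1$, the preceding block provides pilot estimates of $c$ and $\alpha^2$:
\[
\hc_m=\Av_{i\in I_{m-1}}\phi(Z,g^1)_i,\qquad
\ha_m=\frac12\Av_{t_{m-1}<i\Delta_n\le t_m}(\Delta_iZ)^2 .
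\]

Let $\cU$ and $\cU'$ be open intervals, let $f$ be of class $C^3$ on $\cU$, and let $\Lambda:\cU\times\cU'\to(0,\infty)$ be continuous. For $i\in I_m$ put
\[
\lambda_m=\Lambda(\hc_m,\ha_m),\qquad D_i=\phi(Z,g^{\lambda_m})_i-\hc_m,\qquad
\widetilde D_i=\phi(Z,\widetilde g)_i-\hc_m .
\]
The estimator is
\begin{equation}\label{est}
V(f)^n_t=h_n\sum_{m=1}^{[t/h_n]-1}\Big(f(\hc_m)+f'(\hc_m)\Av_{i\in I_m}D_i
+\frac12f''(\hc_m)\Av_{(j,i)\in P_m}\widetilde D_jD_i\Big).
\end{equation}
Here and below, a summand is taken to be $0$ if $(\hc_m,\ha_m)\notin\cU\times\cU'$.

\section{Results: The central limit theorem}\label{sec3}

In this section we take
\begin{equation}\label{tune}
h_n=\ell_n\asymp\Delta_n^{5/16},\qquad u_n\asymp\Delta_n^{1/2}\log(1/\Delta_n),\qquad
v_n\asymp\Delta_n^{9/16}\log(1/\Delta_n),
\end{equation}
and we set
\[
\Psi(\lambda,x,y)=5x^2/\lambda+2xy\lambda+y^2\lambda^3 .
\]

\begin{theo}\label{T1}
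Assume \textup{(N-4)}, and \textup{(R-$H$)} for some $H>2/5$. Assume also that $\alpha$ is c\`adl\`ag, that $c_t,c_{t-}\in\cU$ and that $\alpha_t^2,\alpha_{t-}^2\in\cU'$ for all $t$. Under \eqref{tune}, the processes $\Delta_n^{-1/4}(V(f)^n-V(f))$ converge stably in law, for the Skorokhod topology, to
\[
\int_0^tf'(c_s)\sqrt{\Psi\big(\Lambda(c_s,\alpha_s^2),c_s,\alpha_s^2\big)}\;dW'_s,
\]
where $W'$ is a Brownian motion independent of $\F$, defined on an extension of the space. Moreover, $h_n\sum_{m=1}^{[t/h_n]-1}f'(\hc_m)^2\Psi(\lambda_m,\hc_m,\ha_m)$ converges in probability to the conditional variance of the limit at time $t$.
\end{theo}

For $x,y>0$, the minimum of $\Psi(\cdot,x,y)$ is $8x^{3/2}y^{1/2}$, and it is attained at $\lambda=\sqrt{x/y}$. This gives the second part of the following statement.

\begin{cor}\label{C1}
Assume \textup{(N-4)} and \textup{(R-$H$)} for some $H>2/5$, and let $\alpha$ be c\`adl\`ag.

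\textup{(a)} If $p$ is a positive even integer, Theorem \ref{T1} applies to $\int_0^t|\sigma_s|^p\,ds$ with $\cU=\cU'=\R$. Both $\sigma$ and $\alpha$ may vanish.

\textup{(b)} Suppose that $c$, $\alpha$ and their left limits do not vanish. Take $\cU=\cU'=(0,\infty)$ and $\Lambda(x,y)=\sqrt{x/y}$. Then the conditional variance of the limit is
\begin{equation}\label{eff}
8\int_0^t\alpha_s\,|\sigma_s|^3f'(c_s)^2\,ds .
\end{equation}
For $\int_0^t|\sigma_s|^p\,ds$, with any real $p$, it equals $2p^2\int_0^t\alpha_s|\sigma_s|^{2p-1}\,ds$.
\end{cor}

\begin{rem}
Part (a) has the same target as Theorem 4.1 of \cite{JPV}. Its hypotheses are weaker and the convergence is functional, but the statistic is a different one. When $\sigma$ and $\alpha$ are constant and the noise is Gaussian, \eqref{eff} is the Cram\'er--Rao bound given by \cite{GJ}. For a smooth deterministic $\sigma$, it is the efficient variance for $V(f)_t$ in the limit experiment $dY_t=\sqrt{2\sigma_t}\,dt+\alpha^{1/2}\Delta_n^{1/4}dW_t$ of \cite{Re}.
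\end{rem}

\section{Results: The regularity threshold}\label{sec4}

We now take $t=1$. An estimator $T_n$ is any measurable function of $(Z_{i\Delta_n}:i\Delta_n\le1)$. Throughout this section $f$ is of class $C^3$ on $(0,\infty)$ and $f''(1)\ne0$. This covers $\int_0^1|\sigma_s|^p\,ds$ for every $p\notin\{0,2\}$.

For $L\ge3$, let $\mathcal P(H,L)$ be the class of all models \eqref{X} with \textup{(N-4)} in which, for $s,t\le1$,
\[
|b_t|\le L,\qquad L^{-1}\le c_t\le L,\qquad\int z^4\,Q_t(dz)\le L,\qquad
\E|c_t-c_s|^3\le L^3|t-s|^{3H}.
\]
We call a model \emph{basic} if $X_0=0$, $b=0$, the process $c$ is continuous with values in $[1/2,2]$, and the noise is i.i.d.\ $\mathcal N(0,1)$ and independent of $\F^{(0)}$.

\begin{theo}\label{T2}
Let $1/10\le H\le2/5$ and $r_n=\Delta_n^{5H/(10H+4)}$.

\textup{(a)} There are estimators of the form \eqref{est} with $\sup_{\mathcal P(H,L)}\E|V(f)^n_1-V(f)_1|=\mathrm O(r_n)$.

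\textup{(b)} There is $\kappa>0$ such that
\[
\liminf_n\ \inf_{T_n}\ \sup_{\mathcal P(H,L)}\PP\big(|T_n-V(f)_1|\ge\kappa r_n\big)\ge1/3 .
\]
This remains true if the supremum is restricted to basic models.

\textup{(c)} If $H=2/5$, so that $r_n=\Delta_n^{1/4}$, then \textup{(b)} holds for any given $\kappa$ once $L$ is large enough.
\end{theo}

A minimax bound does not by itself exclude a CLT in each fixed model. The next result does, and so it is the converse of Theorem \ref{T1}.

\begin{theo}\label{T3}
For every $H<2/5$ there is a basic model which satisfies \textup{(R-$H$)}, in which the paths of $c$ are $H$-H\"older, and in which $\Delta_n^{-1/4}(T_n-V(f)_1)$ is not tight for any sequence of estimators $T_n$.
\end{theo}

\begin{rem}
The exponent comes from three error terms in Proposition \ref{key} below. The variation of $c$ over the lag $\ell_n$ costs $\ell_n^{2H}$. Its correlation with the Brownian error of the short windows costs $\ell_n^H(v_n/\ell_n)^{1/2}$. The noise in the short windows costs $\Delta_n^{5/4}v_n^{-3/2}\ell_n^{-1/2}$. The three terms are equal when $v_n=\ell_n^{1+2H}$ and $\ell_n=\Delta_n^{5/(20H+8)}$, and their common value is then $r_n$. With a single window, that is $v_n\asymp\sqrt{\Delta_n}$, the second term would be $\mathrm o(\Delta_n^{1/4})$ only for $H>1/2$.
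\end{rem}

\begin{rem}
At $H=2/5$ the rate $\Delta_n^{1/4}$ is attained. By Theorem \ref{T2}(c), however, the CLT cannot hold uniformly over the basic models in $\mathcal P(2/5,L)$ when $L$ is large. We do not decide whether it can hold in each fixed model at this single value of $H$. Note also that the lower bounds concern general adapted volatilities. A particular family of rough models may be easier.
\end{rem}

\section{The proofs}\label{sec5}

The proofs fall into two independent parts.
\begin{itemize}
\item Sections \ref{s51}--\ref{s54} contain the positive results. They rest on one expansion, which reduces the error of \eqref{est} to a sum of martingale differences.
\item Sections \ref{s55}--\ref{s58} contain the lower bounds. We build a volatility which leaves no trace on an intermediate grid, and we bound the information that passes through the noise between the grid points.
\end{itemize}
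We drop the index $n$, which is always large. The constants $K$ and $K_p$ may change from line to line, and $\|\cdot\|_p$ is the norm in $L^p(\PP)$. Under an $L^p$ norm, vectors and tensors are measured by their Euclidean norm $|\cdot|$.

In the first part we fix a horizon $T$, write $\chi_l$ for $\chi_{l\Delta}$, and work under the following hypothesis. It is removed at the end of Section \ref{s53}.

\begin{hypS}
We have \textup{(N-4)}, and $b$, $c$ and $\int z^4Q_t(dz)$ are bounded. Further, $\sigma\ge0$ and $\|c_t-c_s\|_2\le K|t-s|^H$ on $[0,T]$. Finally $\cU=\cU'=\R$, the function $f$ and its first three derivatives are bounded, and $\Lambda$ is uniformly continuous with values in $[1/K,K]$.
\end{hypS}

We also suppose that
\begin{equation}\label{tune0}
k'\to\infty,\quad v\le\sqrt\Delta\le u,\quad2u\le\ell\le h\to0,\quad u/h\to0,\quad h^{2H}\le Ku/h,
\end{equation}
and we put
\[
\varrho=\sqrt{u/h},\qquad\gamma=\Delta/v^2\ge1,\qquad\tau=\gamma\sqrt{v/\ell},\qquad
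\mu_3=\sup_{s,t\le T,\ |t-s|\le2h}\E|c_t-c_s|^3 .
\]

\subsection{Some estimates}\label{s51}

Uniformly in $\lambda\in[1/K,K]$, the long weights satisfy
\begin{equation}\label{env}
g^\lambda_j+\Delta^{-1/2}|(g^\lambda)'_j|\le\bar g_j:=K\Delta^{-1/4}e^{-\sqrt\Delta\,|j-k/2|/K}1_{\{1\le j\le k\}} .
\end{equation}
Hence $\Delta\sum\bar g_j^2\le K$ and $\Delta\sum\bar g_j\le K\Delta^{1/4}$, while $\sum(g^\lambda)_j'^2\le K$ and $\sum(g^\lambda)_j'^4\le K\sqrt\Delta$. For the short weight, $\sum\widetilde g_j'^2\le K\gamma$. We identify a sequence $g$ with the step function equal to $g_j$ on $((j-1)\Delta,j\Delta]$, so that $\int g^2=1$ for every weight.

Write $X=X_0+B+M$, where $B$ is the drift and $M$ the martingale in \eqref{X}. Omitting $g$ from the notation \eqref{phi}, we decompose
\[
\phi(Z)_i=\bar c_i+e_i,\qquad\bar c_i=\int g(s-i\Delta)^2c_s\,ds,\qquad e_i=e^M_i+e^B_i+e^\chi_i,
\]
where $e_i^M=\phi(M)_i-\bar c_i$, $e_i^B=\phi(X)_i-\phi(M)_i$ and $e_i^\chi=\phi(Z)_i-\phi(X)_i$.

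\begin{lem}\label{L1}
Either let $g=g^\lambda$ with an $\F_{i\Delta}$-measurable $\lambda\in[1/K,K]$, and $(w,\gamma_*)=(u,1)$; or let $g=\widetilde g$ and $(w,\gamma_*)=(v,\gamma)$. Then the three parts of $e_i$ are $\F_{i\Delta+w}$-measurable, $\E(e_i^M\mid\F_{i\Delta})=0$, $\E(e_i^\chi\mid\G_{i\Delta})=0$, and
\[
\E(|e^M_i|^4\mid\F_{i\Delta})\le K,\qquad\E(|e^B_i|^4\mid\F_{i\Delta})\le Kw^2,\qquad
\E(|e^\chi_i|^4\mid\G_{i\Delta})\le K(\gamma_*^4+\gamma_*^2\Xi_i^4),
\]
where $\Xi_i\ge0$ is $\G_{i\Delta}$-measurable and $\E(\Xi_i^4\mid\F_{i\Delta})\le K$.
\end{lem}

\begin{proof}
The claims on $e^M$ and $e^B$ follow from It\^o's isometry, the Burkholder--Davis--Gundy inequality, $|\overline B_i|\le K\sqrt w$ and $\sum g_j'^2\le K\gamma_*\le K/\Delta$.

Summation by parts gives $\overline\chi_i=-\sum g'_j\chi_{i+j-1}$, so all squares of the noise cancel in \eqref{phi}. With $l=i+j-1$ we get
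\begin{equation}\label{echi}
\begin{split}
e^\chi_i={}&2\overline X_i\overline\chi_i+\sum_{j\ne j'}g'_jg'_{j'}\chi_{i+j-1}\chi_{i+j'-1}
+\sum_jg_j'^2(\Delta_lX\Delta_{l+1}\chi+\Delta_l\chi\,\Delta_{l+1}X)\\
&+\sum_jg_j'^2(\chi_{l-1}\chi_l+\chi_l\chi_{l+1}-\chi_{l-1}\chi_{l+1}).
\end{split}
\end{equation}
Given $\G_{i\Delta}$, this is a linear form plus an off-diagonal quadratic form in independent centered variables with bounded fourth moments. By Burkholder's inequality, applied twice for the quadratic form, the $L^4$ norm of each form is at most $K$ times the Euclidean norm of its coefficients. This gives the last bound, with $\Xi_i=|\overline X_i|+\gamma_*^{-1/2}\sum_jg_j'^2(|\Delta_lX|+|\Delta_{l+1}X|)$.
\end{proof}

Let $(\cH_t)$ be $(\F_t)$ or $(\G_t)$. Suppose that $\eta_i$ is $\cH_{i\Delta+w}$-measurable and $\E(\eta_i\mid\cH_{i\Delta})=0$. Each residue class of $i$ modulo $w/\Delta$ then gives a martingale. So for $p=2,4$ and $x\ge w$, and for $i$ ranging over at most $x/\Delta$ consecutive integers,
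\begin{equation}\label{lag}
\Big\|\max_r\Big|\Delta\sum_{i\le r}\eta_i\Big|\,\Big\|_p\le K\sqrt{wx}\,\max_i\|\eta_i\|_p .
\end{equation}
We combine this with Lemma \ref{L1}, bounding the terms $e^B_i$ by the triangle inequality. If the $A_i$ are $\F_{i\Delta}$-measurable, then
\begin{equation}\label{pred}
\Big\|\max_{r\le T/\Delta}\Big|\Delta\sum_{i\le r}A_ie_i\Big|\,\Big\|_2\le K\gamma_*\sqrt w\,\max_i\|A_i\|_2 .
\end{equation}
For sums over at most $x/\Delta$ consecutive integers, with $w\le x\le1$,
\begin{equation}\label{loc}
\Big\|\frac\Delta x\sum e_i\Big\|_4\le K\gamma_*\sqrt{w/x},\qquad
\Big\|\frac\Delta x\sum(e^M_i+e^B_i)\Big\|_4\le K\sqrt{w/x}.
\end{equation}
In particular, $\hc_m$ differs from a deterministic weighted average of $c$ over $[t_{m-1},t_m]$ by at most $K\varrho$ in $L^4$. Since $h^H\le K\varrho$, we have for $s\in[t_m,t_{m+1}]$
\begin{equation}\label{pilot}
\|c_s-\hc_m\|_2\le K\varrho,\qquad\E|c_s-\hc_m|^3\le K(\varrho^3+\mu_3).
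\end{equation}

From now on, for $i\in I_m$, the symbols $\bar c_i$ and $e_i$ refer to $g=g^{\lambda_m}$, whereas $\widetilde c_i$ and $\widetilde e_i$ refer to $\widetilde g$.

\subsection{A key expansion}\label{s52}

The leading term of the error is
\[
Y^n_t=h\sum_{m=1}^{[t/h]-1}f'(\hc_m)\Av_{i\in I_m}e_i .
\]

\begin{prop}\label{key}
Assume \textup{(S)} and \eqref{tune0}. Put $\beta=u/h$ if $\ell=h$, and $\beta=\ell/h$ otherwise. Then
\begin{multline*}
\E\sup_{t\le T}|V(f)^n_t-V(f)_t-Y^n_t|\\
\le K\big(h+\mu_3+\varrho^3+\ell^{2H}+\beta\varrho h^H+\ell^H\sqrt{v/\ell}+\sqrt u\,(\varrho+\tau)+\sqrt v\big).
\end{multline*}
\end{prop}

\begin{proof}
We say that a process has \emph{size} $x$ if the expectation of its supremum norm on $[0,T]$ is at most $Kx$. Let $J_m=(t_m,t_{m+1}]$.

\emph{Step 1.} By Taylor's formula and \eqref{pilot}, $V(f)_t$ equals
\[
\sum_{m=1}^{[t/h]-1}\Big(hf(\hc_m)+f'(\hc_m)\int_{J_m}(c_s-\hc_m)\,ds+\frac12f''(\hc_m)\int_{J_m}(c_s-\hc_m)^2ds\Big)
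\]
up to a term of size $h+\mu_3+\varrho^3$. We compare this with \eqref{est} term by term.

\emph{Step 2.} We have $\Av D_i=\Av e_i+\int q_1(s)(c_s-\hc_m)\,ds$, where $q_1(s)=\Av_{i\in I_m}g(s-i\Delta)^2$ is a probability density on $J_m$. It is at most $1/(\Delta|I_m|)$, with equality at distance more than $2u$ from the endpoints. So $|q_1-1/h|$ is bounded by a deterministic function whose integral over $J_m$ is at most $Ku/h$. Since $q_1-1/h$ has integral $0$,
\[
\E\Big|\int_{J_m}(q_1(s)-1/h)(c_s-\hc_m)\,ds\Big|=\E\Big|\int_{J_m}(q_1(s)-1/h)(c_s-c_{t_m})\,ds\Big|\le K\frac uh\,h^H\le K\varrho^3 .
\]
Thus the linear terms differ by $Y^n$ and a term of size $\varrho^3$. For the quadratic terms we write
\begin{equation}\label{three}
\widetilde D_jD_i=(\widetilde c_j-\hc_m)(\bar c_i-\hc_m)+\widetilde D_je_i+\widetilde e_j(\bar c_i-\hc_m),
\end{equation}
and we note that $|P_m|\asymp h\ell/\Delta^2$.

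\emph{Step 3.} Let $q(s,t)=\Av_{P_m}\widetilde g(s-j\Delta)^2g(t-i\Delta)^2$. This is a probability density on $J_m^2$, supported by $|t-s|\le2\ell$. Let $q_2$ be the mean of its two marginals. By the identity $2xy=x^2+y^2-(x-y)^2$, the average over $P_m$ of the first term in \eqref{three} is
\[
\int q_2(s)(c_s-\hc_m)^2ds-\frac12\iint q(s,t)(c_s-c_t)^2\,ds\,dt .
\]
By \eqref{env}, the double integral has expectation at most $K\ell^{2H}$.

Let $d^+(i)$ and $d^-(i)$ be the numbers of pairs in $P_m$ with first and with second entry $i$. Then
\[
q_2(s)=\frac1{2|P_m|}\sum_i\big(d^+(i)\,\widetilde g(s-i\Delta)^2+d^-(i)\,g(s-i\Delta)^2\big)\le\frac Kh .
\]
If $\ell=h$, then $\Delta d^+(i)=t_{m+1}-i\Delta+\mathrm O(u)$ and $\Delta d^-(i)=i\Delta-t_m+\mathrm O(u)$. So $hq_2=1+\mathrm O(u/h)$ at distance more than $2u$ from the endpoints. If $\ell<h$, then $d^+$ and $d^-$ take the same constant value away from the endpoints. So $hq_2=1+\mathrm O(\ell/h)$ at distance more than $3\ell$ from the endpoints. In both cases $|q_2-1/h|$ has a deterministic bound with integral at most $K\beta$. Moreover, by \eqref{pilot},
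\[
\E\big|(c_s-\hc_m)^2-(c_{t_m}-\hc_m)^2\big|\le K\varrho h^H .
\]
As in Step 2, we may replace $q_2$ by $1/h$ at a cost $K\beta\varrho h^H$. Hence the first term in \eqref{three} reproduces the quadratic term of Step 1, up to size $\ell^{2H}+\beta\varrho h^H$.

\emph{Step 4.} The second term in \eqref{three} contributes partial sums of $\Delta\sum_iA_ie_i$. Here $A_i$ is a bounded $\F_{t_m}$-measurable multiple of $(\Delta/\ell)\sum_{j:(j,i)\in P_m}\widetilde D_j$. It is $\F_{i\Delta}$-measurable, and $\|A_i\|_2\le K(\varrho+\tau)$ by \eqref{loc} and \eqref{pilot}. By \eqref{pred}, this contribution has size $\sqrt u\,(\varrho+\tau)$.

\emph{Step 5.} For the third term in \eqref{three}, let $c_i^*=c_{(i\Delta-\ell)\vee t_m}$. This variable is $\F_{j\Delta}$-measurable whenever $(j,i)\in P_m$. By \eqref{env} and \eqref{pilot}, $\|\bar c_i-c^*_i\|_2\le K\ell^H$ and $\|c_i^*-\hc_m\|_2\le K\varrho$. We split the term as
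\[
\widetilde e_j(c^*_i-\hc_m)+(\widetilde e^M_j+\widetilde e^B_j)(\bar c_i-c^*_i)+\widetilde e^\chi_j(\bar c_i-c^*_i).
\]
In the first part we sum over $i$ first and apply \eqref{pred}. The size is $\gamma\sqrt v\,\varrho=\tau\sqrt\ell\,\varrho\le\tau\sqrt u$.

In the second part we sum over $j$ first, and use \eqref{loc} and the Cauchy--Schwarz inequality. The size is $\ell^H\sqrt{v/\ell}$.

The third part contributes partial sums of $\Delta\sum_jA_j\widetilde e_j^\chi$, where $A_j$ is bounded and $\|A_j\|_2\le K\ell^H$. Now $A_j$ depends on future values of $c$, but it is $\G_{j\Delta}$-measurable. Lemma \ref{L1} and $\|A_j\|_4^2\le K\|A_j\|_2$ give
\[
\E\big(A_j^2(\widetilde e_j^\chi)^2\big)\le K\big(\gamma^2\ell^{2H}+\gamma\ell^H\big)\le K\big(\gamma^2\ell^{2H}+1\big).
\]
By \eqref{lag} for the filtration $(\G_t)$, the size is $\sqrt v\,(\gamma\ell^H+1)\le K\tau\sqrt u+\sqrt v$. This completes the proof.
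\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{s53}

We assume (S) until Step 6. Note that \eqref{tune} implies \eqref{tune0}.

\emph{Step 1.} Write $\log$ for $\log(1/\Delta)$. Since $c$ is bounded, $\mu_3+\ell^{2H}\le K\Delta^{5H/8}$. Further,
\[
\beta\varrho h^H\le\varrho^3\asymp\Delta^{9/32}\log^{3/2},\qquad
\ell^H\sqrt{v/\ell}\asymp\Delta^{1/8+5H/16}\log^{1/2},\qquad
\sqrt u\,\tau\asymp\Delta^{1/4}/\log .
\]
As $H>2/5$, every term in Proposition \ref{key} is $\mathrm o(\Delta^{1/4})$. So it is enough to study $\Delta^{-1/4}Y^n$.

We have seen that $\hc_m$ is within $K\varrho$, in $L^4$, of an average of $c$ over $[t_{m-1},t_m]$. Likewise $\ha_m$ is within $K\sqrt{\Delta/h}$, in $L^2$, of an average of $\alpha^2$ over this interval. Since $\varrho^4/h\to0$ and $\Delta/h^2\to0$,
\begin{equation}\label{unif}
\text{both differences tend to $0$ in probability, uniformly in $m\le T/h$.}
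\end{equation}
In particular, for almost every $s$ and $m=[s/h]$, we have $(\hc_m,\ha_m)\to(c_s,\alpha_s^2)$ in probability.

\emph{Step 2.} Here we remove the drift. We have $Y^n=\Delta\sum A_ie_i$ with bounded $\F_{i\Delta}$-measurable $A_i$. By \eqref{env}, $|\overline B_i|\le K\Delta^{1/4}$, so $\E|e^B_i-2\overline B_i\overline M_i|\le K\sqrt\Delta$. Let $\overline B_i^0=\int g(s-i\Delta)b_{s-u}\,ds$, with $b_s=0$ for $s<0$. This variable is $\F_{i\Delta}$-measurable. By \eqref{lag}, the terms $\overline B_i^0\overline M_i$ therefore contribute $\mathrm O(\sqrt u\,\Delta^{1/4})$ in $L^2$. The rest is bounded in $L^1$ by
\[
K\Delta\sum_i\int\bar g(s-i\Delta)\|b_s-b_{s-u}\|_2\,ds\le K\Delta^{1/4}\int_0^T\|b_s-b_{s-u}\|_2\,ds .
\]
This is $\mathrm o(\Delta^{1/4})$, because translations are continuous in $L^2$.

\emph{Step 3.} Next we freeze the volatility. For $i\in I_m$ put
\[
e^0_i=c_{t_m}(\overline W_i^2-1)+2\sigma_{t_m}\overline W_i\overline\chi_i+\sum_{j\ne j'}g'_jg'_{j'}\chi_{i+j-1}\chi_{i+j'-1}.
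\]
Since $|\sigma_s-\sigma_t|^4\le|c_s-c_t|^2$, we have $\|\overline M_i-\sigma_{t_m}\overline W_i\|_4\le Kh^{H/2}$. With \eqref{env} and \eqref{echi}, this yields $\|e^M_i+e^\chi_i-e^0_i\|_2\le K(h^{H/2}+\Delta^{1/4})$. The difference is centered given $\F_{i\Delta}$. By \eqref{lag} it contributes $\mathrm O(\sqrt u\,(h^{H/2}+\Delta^{1/4}))=\mathrm o(\Delta^{1/4})$.

We are left with the sums $\sum_{m=1}^{[t/h]-1}\zeta_m$ of the martingale differences
\[
\zeta_m=\Delta^{-1/4}hf'(\hc_m)\Av_{i\in I_m}e^0_i .
\]
Write $\E_m=\E(\cdot\mid\F_{t_m})$. By Theorem IX.7.28 of \cite{JS}, these sums converge stably to the claimed limit if the following convergences hold in probability, for all $t\le T$ and all square-integrable martingales $N$:
\begin{gather}
\sum_m\E_m\zeta_m^2\to\int_0^tf'(c_s)^2\Psi\big(\Lambda(c_s,\alpha_s^2),c_s,\alpha_s^2\big)\,ds,\label{c1}\\
\sum_m\E_m\zeta_m^4\to0,\qquad\sum_m\E_m\big(\zeta_m(N_{t_{m+1}}-N_{t_m})\big)\to0 .\label{c2}
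\end{gather}
By \eqref{lag}, $\E\zeta_m^4\le Kh^2u^2/\Delta$. Since $hu^2/\Delta\to0$, the first part of \eqref{c2} holds.

\emph{Step 4.} We prove \eqref{c1}. Write
\[
\sum_{i\in I_m}e_i^0=c_{t_m}\sum_i(\overline W_i^2-1)+2\sigma_{t_m}\sum_lF_l\chi_l+\sum_{l\ne l'}a_{ll'}\chi_l\chi_{l'},
\]
where $F_l=-\sum_i\overline W_i\,g'_{l-i+1}$ and $a_{ll'}=\sum_ig'_{l-i+1}g'_{l'-i+1}$. The three terms are orthogonal under $\E_m$. Put $R_r=\Delta\sum_jg_jg_{j+r}$ and $R'_r=\sum_jg'_jg'_{j+r}$. The conditional second moment is
\begin{equation}\label{second}
2c_{t_m}^2\sum_{i,i'}R_{i-i'}^2+4c_{t_m}\sum_l\E_m(F_l^2\alpha_{l\Delta}^2)+2\sum_{l\ne l'}a_{ll'}^2\,\E_m(\alpha_{l\Delta}^2\alpha_{l'\Delta}^2).
\end{equation}
Here $\sum_l\E_mF_l^2=\sum_{i,i'}R_{i-i'}R'_{i-i'}$ and $\sum_{l,l'}a_{ll'}^2=\sum_{i,i'}R'^2_{i-i'}$. By \eqref{env}, $|R_r|+|R'_r|\le Ke^{-\sqrt\Delta|r|/K}$. So both sums are $\mathrm O(h\Delta^{-3/2})$, whereas $\sum_la_{ll}^2=\mathrm O(h/\Delta)$ is negligible.

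Let $\omega_m=\sup_{s\in J_m}|\alpha_s^2-\alpha_{t_m}^2|$. Each $F_l$ is Gaussian given $\F_{t_m}$. Thus replacing $\alpha$ by $\alpha_{t_m}$ in \eqref{second} changes $\E_m\zeta_m^2$ by at most $Kh\|\omega_m\|_2$ in $L^1$. As $\alpha$ is bounded and c\`adl\`ag, $h\sum_m\|\omega_m\|_2\to0$. After this replacement, \eqref{second} equals
\[
2\sum_{i,i'\in I_m}(c_{t_m}R_{i-i'}+\alpha_{t_m}^2R'_{i-i'})^2+\mathrm O(h/\Delta).
\]
Since $k\sqrt\Delta\to\infty$, Riemann approximation shows that, when $r\sqrt\Delta\to z$ and uniformly in $\lambda\in[1/K,K]$,
\[
R_r\to(1+\lambda|z|)e^{-\lambda|z|},\qquad R'_r\to\lambda^2(1-\lambda|z|)e^{-\lambda|z|}.
\]
Moreover,
\[
2\int_\R\big(x(1+\lambda|z|)+y\lambda^2(1-\lambda|z|)\big)^2e^{-2\lambda|z|}\,dz=\Psi(\lambda,x,y).
\]
Consequently $\sum_m\E_m\zeta_m^2=h\sum_mf'(\hc_m)^2\Psi(\lambda_m,c_{t_m},\alpha_{t_m}^2)+\mathrm o_\PP(1)$. Now \eqref{c1} follows from Step 1 and bounded convergence. The same argument, together with \eqref{unif}, shows that the variance estimator is consistent.

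\emph{Step 5.} We prove the second part of \eqref{c2}. Split $\zeta_m=\zeta^W_m+\zeta_m^\chi$, where $\zeta^W_m$ comes from the terms $c_{t_m}(\overline W_i^2-1)$. By Step 4, each part has second moment at most $Kh$. So for each part, the set of $N$ for which the claim holds is a closed subspace of $L^2$. For the same reason, a bounded number of blocks can be ignored.

The variable $\zeta_m^W$ is a stochastic integral with respect to $W$ over $J_m$. Hence the summands vanish if $N$ is orthogonal to $W$. If $N=\int\nu\,dW$ with a bounded elementary $\nu$, they vanish on every block where $\nu$ is constant, because $\zeta^W_m$ is an even function of the increments of $W$. These two kinds of martingales span a dense subspace.

For $\zeta_m^\chi$, take $N_T$ measurable with respect to $\F^{(0)}$ and finitely many variables $\chi_{s_1},\dots,\chi_{s_r}$. Such variables are dense. Suppose that no $s_l$ lies in $J_m$. Conditioning on $\F^{(0)}$ and on the noise at all times other than the observation times in $J_m$ gives $\E_m(\zeta^\chi_mN_T)=0$. This proves \eqref{c2}, and the theorem under (S).

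\emph{Step 6.} It remains to localize. Replacing $W$ by $\int(1_{\{\sigma\ge0\}}-1_{\{\sigma<0\}})\,dW$, we may assume $\sigma\ge0$. There are $(\F_t^{(0)})$-stopping times $T'$, with $\PP(T'>T)$ arbitrarily close to $1$, such that the following holds on $[0,T')$. We have $c=c^r$ for some $r\ge T$, the processes $b$ and $\int z^4Q_t(dz)$ are bounded, and $(c,\alpha^2)$ stays in a compact rectangle $C\times C'\subset\cU\times\cU'$ with $C\subset[0,\infty)$.

Replace $b$ and $\chi$ by $b1_{[0,T')}$ and $\chi1_{[0,T')}$, and replace $c$ by the projection of $c^r$ on $C$. Modify $f$ and $\Lambda$ outside neighborhoods of $C$ and $C\times C'$ so that (S) holds. On $\{T'>T\}$, the observations up to time $T$ and the target are unchanged. By \eqref{unif}, so are the estimators, except on a set whose probability tends to $0$. The theorem follows. \qed

\subsection{Proof of Theorem \ref{T2}(a)}\label{s54}

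Take $\Lambda\equiv1$, and modify $f$ outside $[1/L,L]$ so that (S) holds uniformly over the class. With $\ell_0=\Delta^{5/(20H+8)}$, we have $r_n=\ell_0^{2H}$ and $\sqrt\Delta=\ell_0^{2H+4/5}$. Choose
\[
\sqrt\Delta\le u\sim\sqrt\Delta,\qquad\ell\sim3\ell_0,\qquad v\sim\ell_0^{1+2H},\qquad h\sim\Delta^{1/(4H+2)} .
\]
Then \eqref{tune0} holds; the condition $2u\le\ell$ is where $H\ge1/10$ is used.

We have $\varrho\asymp h^H$, so $\mu_3+\varrho^3\le Kh^{3H}\le Kr_n$, because $3/(4H+2)>5/(10H+4)$. Next, $\beta\varrho h^H\le K\ell h^{2H-1}\le K\ell^{2H}$. The terms $\ell^{2H}$, $\ell^H\sqrt{v/\ell}$ and $\sqrt u\,\tau$ are all of order $r_n$. Finally, $h+\sqrt u+\sqrt v\le K\Delta^{1/4}\le Kr_n$, and $\E|Y^n_1|\le K\sqrt u$ by \eqref{pred}. Proposition \ref{key} gives the result. \qed

\subsection{A hidden volatility}\label{s55}

The notation of the first part is no longer in force. We write $\KL$ for the Kullback--Leibler divergence, and $\Phi$ and $\varphi$ for the standard normal distribution function and density. The lower bounds rest on the following proposition, in which all constants are absolute.

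\begin{prop}\label{block}
There is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, let $N\ge\eps^{-2}$ be an integer, and let $v$ be a multiple of $\Delta$. Put
\[
a=\eps/\sqrt N,\qquad\ell=Nv,\qquad\delta=v\sqrt{2/\Delta},
\]
and suppose that $1/N\le\delta\le\eps_0$. Then there is a martingale $X=\int\sqrt c\,dW$ on $[0,\ell]$ such that:
\begin{itemize}
\item[\textup{(i)}] $c$ is continuous, $c_0=c_\ell=1$, $|c-1|\le Ka$, and $\|c_t-c_s\|_p\le K_p\,a\sqrt{|t-s|/\ell}$ for all $p\ge2$;
\item[\textup{(ii)}] $|\E c_t-1|\le Ka^4$, and $\ell^{-1}\int_0^\ell\E(c_t-1)^2dt\ge a^2/8-Ka^3$;
\item[\textup{(iii)}] if $P$ is the law of $(X_\ell,(X_{i\Delta}+\chi_i)_{1\le i\le\ell/\Delta})$, with independent $\mathcal N(0,1)$ noise, and $P_0$ is the same law for $c\equiv1$, then $\KL(P\,\|\,P_0)\le K\eps^2\delta^5$.
\end{itemize}
\end{prop}

The assumptions imply $1/N\le a\le N^{-1/2}$ and $a^2\le\delta$. In this subsection we construct $X$ and prove (i) and (ii). We need to know that a centered scale mixture of normal laws is normal up to the second order.

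\begin{lem}\label{LG}
Let $\vartheta$ be a centered variable with $|\vartheta|\le2a$, where $a$ is small. Put $F(y)=\E\,\Phi(y/\sqrt{1+\vartheta})$ and $G=\Phi^{-1}\circ F$. Then $G$ is odd and smooth, and
\[
|G'-1|\le Ka,\qquad|G'(y)-1|+|G''(y)|\le Ka^2(1+|y|^5).
\]
\end{lem}

\begin{proof}
By symmetry we may take $y>0$. Clearly $G(y)=y(1+\mathrm O(a))$. Let $\rho=\varphi/(1-\Phi)$. We have $1/\rho(y)=\int_0^\infty e^{-yz-z^2/2}dz$ and $y/\rho(y)=\int_0^\infty e^{-z-z^2/(2y^2)}dz$. So $\rho$ increases and $\rho(y)/y$ decreases, whence $\rho(y(1+\mathrm O(a)))=\rho(y)(1+\mathrm O(a))$. Now $\rho(G)G'=F'/(1-F)$ is a weighted average of the numbers $\rho(y/s)/s$, with $s=\sqrt{1+\vartheta}$. This gives $|G'-1|\le Ka$.

Differentiating $\varphi(G)G'=F'$, we get
\begin{equation}\label{G2}
G''=GG'^2+F''/\varphi(G)=GG'^2+G'F''/F' .
\end{equation}
Thus $|G''(y)|\le Ky$, and the second claim holds when $ay^2>1$.

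If $ay^2\le1$, we expand in $\vartheta$ to the second order and use $\E\vartheta=0$. We find that $|F(y)-\Phi(y)|\le Ka^2(1+y^3)\varphi(y)$, and that $F'(y)/\varphi(y)$ and $-F''(y)/(y\varphi(y))$ are both $1+\mathrm O(a^2(1+y^4))$. Between $y$ and $G(y)$ we have $\varphi\ge\varphi(y)/K$, so $|G(y)-y|\le Ka^2(1+y^3)$. Hence $\varphi(y)/\varphi(G(y))=1+\mathrm O(a^2(1+y^4))$. The claim follows from $G'=F'/\varphi(G)$ and \eqref{G2}.
\end{proof}

We construct the process on $[0,N]$, which consists of $N$ \emph{cells} of length $1$. The process of the proposition is then $\sqrt v\,X_{t/v}$. Let $\eta$ be a symmetric random sign, let $U_1,\dots,U_N$ be $\mathcal N(0,1)$, and let $W_1^*,\dots,W_N^*$ be Brownian motions on $[0,1]$, all of them independent.

\emph{The values on the grid.} Put $a_j=a\sin(\pi(j-1)/(N-1))$ and $\widehat\eta_0=0$. Define recursively
\[
\theta_j=a_j(\eta-\widehat\eta_{j-1}),\qquad\zeta_j=\sqrt{1+\theta_j}\;U_j,\qquad\widehat\eta_j=\E(\eta\mid\zeta_1,\dots,\zeta_j).
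\]
Given $\zeta_1,\dots,\zeta_{j-1}$, the variable $\theta_j$ is centered. Let $G_j$ be the function that Lemma \ref{LG} associates with its conditional law, and set $\xi_j=G_j(\zeta_j)$. Then $\xi_j$ is $\mathcal N(0,1)$ given $\zeta_1,\dots,\zeta_{j-1}$. Therefore \emph{the vector $\xi=(\xi_1,\dots,\xi_N)$ is exactly standard normal}. Its coordinates will be the increments of $X$ over the cells.

\emph{The path inside the cells.} Let $\Gamma^0_j=\int G_j'(x\sqrt{1+\theta_j})\varphi(x)\,dx$. Put $d_1=0$ and, for $j\ge2$,
\[
d_j=(1+\theta_{j-1})\,G'_{j-1}(\zeta_{j-1})^2/(\Gamma_j^0)^2-1-\theta_j .
\]
Then $|d_j|\le Ka$. The function $\psi(t)=(1-t)(1-3t)$ satisfies $\psi(0)=1$, $\psi(1)=0$ and $\int_0^1\psi=0$. For $t\in[0,1]$ define
\begin{gather*}
\nu_j(t)=1+\theta_j+d_j\psi(t),\qquad\epsilon_j(t)=\sqrt{\nu_j(t)/(1+\theta_j)},\\
W_j(t)=W_j^*(t)+\Big(U_j-\int_0^1\epsilon_j\,dW_j^*\Big)\int_0^t\epsilon_j(s)\,ds .
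\end{gather*}
The function $\epsilon_j$ is a unit vector of $L^2[0,1]$ which depends only on $\eta,U_1,\dots,U_{j-1}$. So $W_j$ is a Brownian motion independent of $(\eta,W_1,\dots,W_{j-1})$, and $\int_0^1\sqrt{\nu_j}\,dW_j=\zeta_j$. Let $W$ be the concatenation of the $W_j$, and let $(\cH_t)$ be the usual augmentation of the filtration generated by $\eta$ and $W$. Set
\[
X_j(t)=\E(G_j(\zeta_j)\mid\cH_{j-1+t}),\qquad\Gamma_j(t)=\E(G'_j(\zeta_j)\mid\cH_{j-1+t}).
\]
As $G_j$ is odd, $X_j(0)=0$. Also $X_j(1)=\xi_j$ and $\Gamma_j(0)=\Gamma^0_j$. It\^o's formula gives
\[
dX_j=\sqrt{\nu_j}\,\Gamma_j\,dW_j,\qquad d\Gamma_j=\sqrt{\nu_j}\;\E(G_j''(\zeta_j)\mid\cH_{j-1+t})\,dW_j .
\]
Let $X$ be the concatenation of the $X_j$. Then $X=\int\sqrt c\,dW$, with $c_{j-1+t}=\nu_j(t)\Gamma_j(t)^2$. The choice of $d_j$ makes $c$ continuous. Since $a_1=a_N=0$, we have $c_0=c_N=1$, and Lemma \ref{LG} gives $|c-1|\le Ka$.

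\begin{proof}[Proof of Proposition \ref{block}\,\textup{(i)} and \textup{(ii)}]
By Bayes' formula, the posterior log-odds of $\eta$ move by at most $Ka(1+\zeta_j^2)$ at step $j$. So the same bound holds for $|\widehat\eta_j-\widehat\eta_{j-1}|$. As $\widehat\eta$ is a martingale, $\|\widehat\eta_j-\widehat\eta_i\|_p\le K_pa\sqrt{j-i}$ for $i<j$. It follows that
\begin{equation}\label{theta}
\|\theta_j-\theta_i\|_p\le K_p\Big(a\,\frac{j-i}N+a^2\sqrt{j-i}\Big)\le K_p\,a\sqrt{\frac{j-i}N},
\end{equation}
and in particular $\|\theta_j-\theta_{j-1}\|_p\le K_pa^2$. Lemma \ref{LG} gives $\|\Gamma_j(t)-1\|_p\le K_pa^2$ and $\|\Gamma_j(t)-\Gamma_j(s)\|_p\le K_pa^2\sqrt{|t-s|}$. Therefore
\begin{equation}\label{ctheta}
\|d_j\|_p\le K_pa^2,\qquad\|c_{j-1+t}-1-\theta_j\|_p\le K_pa^2,
\end{equation}
and $\|c_t-c_s\|_p\le K_pa^2\sqrt{|t-s|}$ within a cell. By continuity this extends to all $|t-s|\le1$. For $|t-s|>1$ we use \eqref{theta} and \eqref{ctheta}. This proves (i).

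Given $\cH_{j-1}$, the variance of $\Gamma_j(t)$ is at most $Ka^4$, by Lemma \ref{LG}. Hence there are numbers $x_j$ and $x'_j$ such that
\[
\E c_{j-1+t}=x_j+x_j'\psi(t)+\mathrm O(a^4),\qquad0\le t\le1 .
\]
Integrating over $t$ and using $\E\xi_j^2=1$, we get $x_j=1+\mathrm O(a^4)$. Taking $t=1$ shows that $\E c_j=1+\mathrm O(a^4)$ for every $j$. Taking $t=0$ then shows that $x'_j=\mathrm O(a^4)$. This is the first part of (ii).

Finally, $\E\widehat\eta_j^2\le K\eps^2\le1/2$, so $\E\theta_j^2=a_j^2(1-\E\widehat\eta_{j-1}^2)\ge a_j^2/2$. As $\sum a_j^2=a^2(N-1)/2$, the second part of (ii) follows from \eqref{ctheta}.
\end{proof}

\subsection{Auxiliary results on Gaussian observations}\label{s56}

The first lemma shows that a weak linear observation of $\xi$ says little about functions which have a sign symmetry.

\begin{lem}\label{Lpar}
Let $\xi$ be standard normal in $\R^N$, and let $(\xi,A)$ be jointly Gaussian. Let $S$ be the covariance matrix of $\E(\xi\mid A)$, and put $s=\max_jS_{jj}$. Let $F=F(\xi)\in L^2$ be, in each coordinate, either even or odd.

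\textup{(a)} If $\E F=0$, then $\|\E(F\mid A)\|_2^2\le s\|F\|_2^2$.

\textup{(b)} If $F$ is orthogonal to all polynomials of degree at most $2$, then $\|\E(F\mid A)\|_2^2\le15s^2\|F\|_2^2$.
\end{lem}

\begin{proof}
Let $T_r$ be the symmetric tensors in the Hermite expansion of $F$, so that $\|F\|_2^2=\sum r!\,|T_r|^2$. Two copies of $\xi$ which are independent given $A$ have cross-covariance $S$. Hence
\[
\|\E(F\mid A)\|_2^2=\sum_rr!\,\langle T_r,S^{\otimes r}T_r\rangle .
\]
Since $0\le S\le I$, we have $S^{\otimes r}\le S^{\otimes q}\otimes I^{\otimes(r-q)}$ for $q\le r$. If $D$ is a diagonal matrix of signs, then $D^{\otimes r}T_r=\pm T_r$. Averaging over all such $D$ gives
\[
\langle T_r,S^{\otimes r}T_r\rangle\le\|M_q\|_{\rm op}\,|T_r|^2,\qquad M_q=\Av_D\,(DSD)^{\otimes q}.
\]
The matrix $M_1$ is the diagonal part of $S$, which proves (a).

The entries of $M_3$ equal $S_{i_1j_1}S_{i_2j_2}S_{i_3j_3}$ if the six indices can be grouped into three pairs of equal indices, and they vanish otherwise. Fix $(i_1,i_2,i_3)$ and one of the $15$ pairings. If every $j$ is paired with an $i$, there is at most one entry, and it is bounded by $s^3$. Otherwise two of the $j$'s are paired together and the third is determined. The absolute entries then sum to at most $s\max_{i,i'}\sum_j|S_{ij}S_{i'j}|\le s^2$, because $\sum_jS_{ij}^2\le S_{ii}$. So the absolute row sums of the symmetric matrix $M_3$ are at most $15s^2$, which proves (b).
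\end{proof}

\begin{lem}\label{Lmix}
Let $y$ and $y^*$ be random vectors with $\|y\|_p+\|y^*\|_p\le K\sqrt p$ for all $p\ge2$, and let $\cA$ be a $\sigma$-field. Let $\chi^*$ be a standard normal vector independent of $(y,y^*,\cA)$, and let $P^*$ be the law of $\delta y^*+\chi^*$. If $\delta$ is small enough, depending only on $K$, then
\[
\E\,\KL\big(\mathcal L(\delta y+\chi^*\mid\cA)\,\|\,P^*\big)\le2\sum_{r\ge1}\frac{\delta^{2r}}{r!}\big\|\E(y^{\otimes r}\mid\cA)-\E\,y^{*\otimes r}\big\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $\mathbf n$ be the law of $\chi^*$. The two laws have densities $q$ and $q^*$ with respect to $\mathbf n$. These are the mixtures of $x\mapsto\exp(\delta\langle z,x\rangle-\delta^2|z|^2/2)$ over the law of $y$ given $\cA$ and over the law of $y^*$. By Jensen's inequality, $q^*\ge\exp(-\delta^2\E|y^*-\E y^*|^2/2)\,\exp(\delta\langle\E y^*,x\rangle-\delta^2|\E y^*|^2/2)$. We only use the lemma for a centered $y^*$, and \emph{we assume this from now on}; then $q^*\ge1/2$. So the divergence is at most $\int(q-q^*)^2/q^*\,d\mathbf n\le2\int(q-q^*)^2\,d\mathbf n$. The inner product in $L^2(\mathbf n)$ of two of the exponentials above is $\exp(\delta^2\langle z,z'\rangle)$. Expanding it in a power series, which the moment bounds permit, gives the claim.
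\end{proof}

We stress that Lemma \ref{Lmix} is asserted, and used, only under the condition $\E y^*=0$.

\begin{lem}\label{Lpin}
Let $F=F(Y)$ be a function of a random vector $Y$. Let $I$ be the conditional mutual information between $Y$ and $B$ given $A$. Then
\[
\|\E(F\mid A,B)-\E(F\mid A)\|_2^2\le K\|F\|_6^2\,I^{2/3}.
\]
\end{lem}

\begin{proof}
Let $P'$ and $P''$ be the conditional laws of $Y$ given $(A,B)$ and given $A$, so that $I=\E\,\KL(P'\|P'')$. The inequalities of H\"older and Pinsker give
\[
\Big|\int F\,d(P'-P'')\Big|^2\le\Big(\int|F|^3\,d(P'+P'')\Big)^{2/3}\big(2\KL(P'\|P'')\big)^{2/3}.
\]
Take expectations, and apply H\"older's inequality with the exponents $3$ and $3/2$.
\end{proof}

\subsection{Proof of Proposition \ref{block}(iii)}\label{s57}

\emph{Step 1: splitting the observations.} Each cell contains $k'=v/\Delta$ observation times. For $z\in\R^N$, let $\widehat z$ be the linear interpolation on $[0,N]$ of the partial sums of $z$. Then $X=\widehat\xi+R_j$ on the $j$th cell, where $R_j(t)=X_j(t)-t\xi_j$. Let $y_j\in\R^{k'}$ have the coordinates $R_j(i/k')/\sqrt{k'}$, for $1\le i\le k'$.

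Write the noise as $\chi'+\chi''$, with independent $\mathcal N(0,1/2)$ summands, and put
\[
A=\Big(\sum_j\xi_j,\ \big(\sqrt v\,\widehat\xi(l/k')+\chi'_l\big)_{1\le l\le Nk'}\Big),\qquad B_j=\delta y_j+\chi^*_j .
\]
Here the standard normal vector $\chi_j^*$ consists of the variables $\sqrt2\,\chi''_l$ of the $j$th cell. Since $\delta^2=2vk'$, the observations in (iii) are a fixed function of $(A,B_1,\dots,B_N)$.

Define $y_j^*$ like $y_j$, with $W_j^*$ in place of $X_j$. It is centered. Let $P^*$ be the law of $\delta y_j^*+\chi_j^*$. When $c\equiv1$, the $B_j$ are i.i.d.\ with law $P^*$ and independent of $A$. The law of $A$ is the same in both models, because $\xi$ is standard normal. With $\cA_j=\sigma(A,B_1,\dots,B_{j-1})$, the chain rule therefore gives
\begin{equation}\label{chain}
\KL(P\,\|\,P_0)\le\sum_{j=1}^N\E\,\KL\big(\mathcal L(B_j\mid\cA_j)\,\|\,P^*\big).
\end{equation}

\emph{Step 2: one cell.} Let $\cK=\sigma(\eta,U_1,\dots,U_N)=\sigma(\eta,\xi)$. The vector $y_j$ is a function of $\eta$, the $U_i$ and $W_j^*$. So $A,B_1,\dots,B_N$ are independent given $\cK$, and $y_j^*$ is independent of $\cK\vee\cA_j$.

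The bridges of $W_j$ and $W_j^*$ differ by at most $K|d_j|\,|U_j-\int\epsilon_j\,dW_j^*|$, and the variable in the last factor is $\mathcal N(0,2)$. Together with \eqref{ctheta} and $|c-1|\le Ka$, this yields for all $p\ge2$
\begin{equation}\label{couple}
\|y_j-\sqrt{1+\theta_j}\;y_j^*\|_p\le K_pa^2,\qquad\|y_j-y_j^*\|_p\le Ka\sqrt p,\qquad\|y_j^*\|_p\le K\sqrt p .
\end{equation}
In particular, $\mu_j=\E(y_j\mid\cK)$ satisfies $\|\mu_j\|_p\le K_pa^2$.

We apply Lemma \ref{Lmix}, where $\cA$ is either $\cK$ or $\cA_j$. For $r=1$, we have $\E(y_j\mid\cA)=\E(\mu_j\mid\cA)$. For $r=2$, \eqref{couple} shows that $\E(y_j^{\otimes2}\mid\cA)-\E y_j^{*\otimes2}$ equals $\E(\theta_j\mid\cA)\,\E y_j^{*\otimes2}$, up to $Ka^2$ in $L^2$. For $r\ge3$, \eqref{couple} gives $\|y_j^{\otimes r}-y_j^{*\otimes r}\|_2^2\le a^2(Kr)^r$, so these terms add up to at most $Ka^2\delta^6$. Using $a^2\le\delta$, we obtain
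\begin{equation}\label{cell}
\E\,\KL\big(\mathcal L(B_j\mid\cA)\,\|\,P^*\big)\le K\big(\delta^2\|\E(\mu_j\mid\cA)\|_2^2+\delta^4\|\E(\theta_j\mid\cA)\|_2^2+\delta^5a^2\big).
\end{equation}

For $\cA=\cK$, the right-hand side is at most $K\delta^3a^2$. The mutual information between $(\eta,\xi)$ and $(B_1,\dots,B_{j-1})$ given $A$ is at most the sum of these divergences over the first $j-1$ cells. It is thus at most $K\delta^3$. By Lemma \ref{Lpin},
\begin{equation}\label{drop}
\|\E(\mu_j\mid\cA_j)-\E(\mu_j\mid A)\|_2^2\le Ka^4\delta^2,\qquad
\|\E(\theta_j\mid\cA_j)-\E(\theta_j\mid A)\|_2^2\le Ka^2\delta^2 .
\end{equation}

\emph{Step 3: what $A$ reveals.} We first show that $s\le4\delta$, in the notation of Lemma \ref{Lpar}. Given $A$, the vector $\xi$ is Gaussian on a translate of the hyperplane $\sum z_i=0$. Its precision form there is $|z|^2+2v\sum_l\widehat z(l/k')^2$. Hence
\[
1-S_{jj}=\sup\Big\{\frac{z_j^2}{|z|^2+2v\sum_l\widehat z(l/k')^2}:\ z\ne0,\ \sum_iz_i=0\Big\}.
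\]
Let $J$ be a set of $q=\lceil1/\delta\rceil\le N$ consecutive indices containing $j$, and take $z=1_{\{j\}}-1_J/q$. Then $|z|\le1$ and $|\widehat z|\le1$, and $\widehat z$ vanishes outside the cells in $J$. So $1-S_{jj}\ge(1-1/q)^2/(1+\delta^2q)\ge1-4\delta$.

Next, changing the sign of one pair $(U_i,W_i^*)$ preserves the law of the construction. It changes the signs of $\xi_i$ and $y_i$. It leaves unchanged the other $\xi_l$ and $y_l$, and all the $\theta_l$. Consequently $\E(\theta_j\mid\xi)$ is even in every coordinate, and it has mean $0$. Since $A$ is independent of $\eta$ given $\xi$, Lemma \ref{Lpar}(a) gives
\begin{equation}\label{damp1}
\|\E(\theta_j\mid A)\|_2^2\le K\delta a^2 .
\end{equation}
In the same way, $\E(\mu_j\mid\xi)$ is odd in $\xi_j$ and even in the other coordinates. Its projection on the polynomials of degree at most $2$ is therefore $\xi_j\E(\xi_jy_j)$. By the martingale property and part (ii),
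\[
\E(\xi_jR_j(t))=\E X_j(t)^2-t=\int_0^t(\E c_{j-1+r}-1)\,dr=\mathrm O(a^4).
\]
Applying Lemma \ref{Lpar}(b) to each coordinate of the remainder, we get
\begin{equation}\label{damp2}
\|\E(\mu_j\mid A)\|_2^2\le K(a^8+\delta^2a^4)\le K\delta^2a^4 .
\end{equation}

\emph{Step 4.} Insert \eqref{drop}, \eqref{damp1} and \eqref{damp2} into \eqref{cell}, with $\cA=\cA_j$. Each term in \eqref{chain} is then at most $K(\delta^4a^4+\delta^5a^2)\le K\delta^5a^2$. As $Na^2=\eps^2$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{T2}(b), (c) and of Theorem \ref{T3}}\label{s58}

Let $1/10\le H\le2/5$ and $\ell_0=\Delta^{5/(20H+8)}$. Take $x=1$, except in the proof of (c), where $H=2/5$ and $x>0$ is arbitrary. We apply Proposition \ref{block} with
\[
N=\lceil x^4\ell_0^{-2H}\rceil,\qquad v=\Delta\lceil x\ell_0^{1+2H}/\Delta\rceil .
\]
Then
\[
\ell\sim x^5\ell_0,\qquad\delta\sim\sqrt2\,x\,\ell_0^{1/5},\qquad a^2\sim\eps^2x^{-4}r_n,\qquad N\delta\ge\sqrt2\,x^5\ell_0^{1/5-2H}.
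\]
So its assumptions hold for large $n$.

Place independent copies of the block one after another in $[0,1]$, starting at an observation time, and let $c=1$ elsewhere. Let $\mathcal T\le1$ be the total length of this string of blocks. The signs $\eta$ of all blocks are included in $\F_0^{(0)}$. With independent $\mathcal N(0,1)$ noise, this defines a basic model. It has three properties.

First, $c=1$ at the endpoints of the blocks. So by (i),
\begin{equation}\label{hold}
\|c_t-c_s\|_p\le K_p\,a\big(1\wedge|t-s|/\ell\big)^{1/2}\le K_p\,\eps\,x^{-2-5H}|t-s|^H .
\end{equation}

Second, the observations are a function of the independent block data in (iii), and of variables whose law does not depend on the blocks. So the divergence from the model $c\equiv1$ is at most $K\eps^2\delta^5/\ell\le K\eps^2$, where $K$ does not depend on $x$. We fix $\eps$ so small that the total variation distance is at most $1/4$ and that, for $x=1$, the model belongs to $\mathcal P(H,3)$.

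Third, by (ii) and Taylor's formula, the mean of $V(f)_1-f(1)$ is at least $\mathcal T(|f''(1)|a^2/16-K_fa^3)$ in absolute value. By the independence of the blocks, its standard deviation is at most $K_fa\sqrt{\mathcal T\ell}$. Therefore, as soon as $\ell/(\mathcal Ta^2)\to0$,
\begin{equation}\label{gap}
\PP\big(|V(f)_1-f(1)|\ge\mathcal T|f''(1)|a^2/20\big)\to1 .
\end{equation}
Note that $\ell/a^2\to0$, because $H<1/2$.

\begin{proof}[Proof of Theorem \ref{T2}\,\textup{(b)} and \textup{(c)}]
Take $[1/\ell]$ blocks, so that $\mathcal T\to1$, and put $\kappa=|f''(1)|\eps^2x^{-4}/50$. Given $T_n$, let $E_n=\{|T_n-f(1)|<\kappa r_n\}$. In the model $c\equiv1$, the error is at least $\kappa r_n$ outside $E_n$. In the model just constructed, the error is at least $\kappa r_n$ on the intersection of $E_n$ with the event in \eqref{gap}. So the two error probabilities add up to at least $3/4-\mathrm o(1)$, and one of them is eventually at least $1/3$.

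With $x=1$ this is (b). For (c), choose $x$ so small that $\kappa$ exceeds the given value. By \eqref{hold}, both models belong to $\mathcal P(2/5,L)$ once $L$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $H'\in[1/10,2/5)$ with $H'>H$, and use the construction above with $H'$ and $x=1$. For each $q\ge1$ we pick a stage $n_q$, and we place in $[2^{-q},2^{1-q}]$ a string of blocks of that stage, of total length at least $2^{-q-1}$. Since $r_n\Delta_n^{-1/4}\to\infty$, the stages can be chosen to increase so fast that, with the parameters of stage $n_q$,
\[
2^{-q}r_{n_q}\Delta_{n_q}^{-1/4}\to\infty,\qquad2^q\ell/a^2\to0 .
\]
The strings are independent. The $q$th string is either kept or replaced by $c\equiv1$, according to an independent fair coin which is $\F_0^{(0)}$-measurable. Outside the strings, $c=1$.

This is a single basic model. As in \eqref{hold}, $\|c_t-c_s\|_p\le K_p|t-s|^{H'}$ for all $p$. So (R-$H$) holds, and by Kolmogorov's criterion the paths of $c$ are $H$-H\"older.

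At stage $n_q$, condition on the volatility, the increments of $X$ and the noise outside the $q$th string. These are independent of the string and of its coin. The contribution to $V(f)_1$ from outside the string is then known, and the two values of the coin give two laws of the observations at total variation distance at most $1/4$. The preceding argument and \eqref{gap} show that, for some $\kappa'>0$ and any estimators $T_n$,
\[
\liminf_q\ \PP\big(|T_{n_q}-V(f)_1|\ge\kappa'\,2^{-q}r_{n_q}\big)\ge3/8 .
\]
Hence $\Delta_n^{-1/4}(T_n-V(f)_1)$ is not tight.
\end{proof}

\end{document}
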